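\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\title{Special Bessel periods on the whole cuspidal spectrum of $\SO(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove an exact formula for the special Bessel period for $\SO(2n+1)\times\SO(2)$, with $\SO(2)$ anisotropic, on every irreducible cuspidal automorphic representation over every number field. For generic Arthur parameters it is the formula conjectured by Liu. Furusawa and Morimoto obtained that formula over totally real fields, for tempered representations with a non-zero period and discrete series at infinity. Three families of non-generic parameters can also support the period. For these we prove, in every rank, formulas of a different shape, whose local factors are integrals of matrix coefficients over the unipotent part of the Bessel subgroup alone.
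\end{abstract}
\maketitle

\section{Introduction}

According to Gross and Prasad \cite{GP}, Bessel periods on special orthogonal groups detect the non-vanishing of central $L$-values. For tempered representations, Ichino and Ikeda \cite{II} in co-dimension one, and Liu \cite{Liu} in general, sharpened this prediction to an identity.

Furusawa and Morimoto \cite[Theorem 1]{FM1} proved Liu's identity for $\SO(2n+1)\times\SO(2)$ and the trivial character of $\SO(2)$. They assume that the field is totally real, that the representation is tempered, that its archimedean components are discrete series, and that the period is non-zero. They remove the last assumption under Arthur's conjectures. In \cite{FM2} they treat arbitrary characters in the tempered case for $n=2$.

Less is known for non-generic parameters. Gan, Gross and Prasad \cite{GGP} conjectured a non-vanishing criterion, which Haan and Kwon \cite{HK} recently studied for $\SO(2n)\times\SO(3)$. Jiang and Soudry \cite{JS2} found the CAP data of the cuspidal representations of split $\SO(2n+1)$ having a special Bessel period. Qiu \cite{Qi} obtained exact formulas for $n=2$. We know of no such formula for $n\ge3$.

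Here we compute the special Bessel period of every cuspidal representation.

\subsection{Notation}
Let $F$ be a number field, $\A$ its adele ring and $\psi$ a non-trivial character of $\A/F$. Fix a quadratic extension $E=F(\sqrt\lambda)$, with quadratic character $\chi$. Write $[Q]=Q(F)\backslash Q(\A)$ and $Q_v=Q(F_v)$. Representations are taken on their smooth vectors, and linear forms are continuous.

The letter $\Sigma$ denotes any sufficiently large finite set of places. Outside $\Sigma$ all our data are unramified, and the finitely many constants in $F^\times$ that occur are units. \emph{All global $L$-functions are partial, with the factors in $\Sigma$ removed.} Put $\Delta_k=\prod_{j=1}^k\zeta(2j)$.

Adelic groups carry Tamagawa measures. For $v\in\Sigma$ we use the measure given by an $F$-rational gauge form and the self-dual measure on $F_v$. The integral points outside $\Sigma$ then have volume $1$ for a unipotent group, $\Delta_k^{-1}$ for an odd orthogonal or symplectic group of rank $k$, and $L(1,\chi)^{-1}$ for $E^\times/F^\times$.

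\subsection{Special Bessel periods}
Let $n\ge2$ and $G=\SO(V)$, where
\[
V=\mathbb H^{n-1}\oplus Fe\oplus V_E,\qquad (e,e)=\lambda,
\]
$\mathbb H$ is the hyperbolic plane and $V_E$ is similar to the norm form of $E$. These are the groups considered in \cite{FM1}. Let $e_{\pm1},\dots,e_{\pm(n-1)}$ be a hyperbolic basis of $\mathbb H^{n-1}$ and put $e_n=e$. The Bessel subgroup and its character are
\begin{equation}\label{bessel}
\begin{gathered}
R=\{g\in G: ge_i\in e_i+\textstyle\sum_{j<i}Fe_j\ \text{ for }1\le i\le n\},\\
\psi_R(g)=\psi\big(\textstyle\sum_{i<n}(ge_{i+1},e_{-i})\big).
\end{gathered}
\end{equation}
We have $R=D\ltimes S$, with $D=\SO(V_E)$ and $S$ unipotent. Put $\psi_S=\psi_R|_S$. For a subgroup $Q$ with a character $\psi_Q$ let $\cP_Q(\phi)=\int_{[Q]}\phi\,\psi_Q^{-1}$. The special Bessel period is $B=\cP_R$.

\subsection{Local integrals}
Let $\|\cdot\|$ be the Hilbert--Schmidt norm of matrices at archimedean places and the maximum norm at finite places. Fix $\rho\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. For a smooth function $\Phi$ on the ambient group, define
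\[
\int_{Q_v}^*\Phi\,\psi_Q^{-1}=\lim_{T\to\infty}\int_{Q_v}\rho(\|q\|/T)\,\Phi(q)\,\psi_Q(q)^{-1}\,dq
\]
when the limit exists. This is the usual integral if $\Phi$ is integrable on $Q_v$.

On the vectors of a cuspidal representation $\pi$ that are spherical outside $\Sigma$, factor the Petersson product as $\prod_{v\in\Sigma}\langle\ ,\ \rangle_v$. For decomposable vectors put
\[
\cI_Q(\phi,\phi')=\prod_{v\in\Sigma}\int_{Q_v}^*\langle\pi_v(q)\phi_v,\phi_v'\rangle_v\,\psi_Q(q)^{-1}\,dq .
\]

\subsection{Main theorem}
A \emph{generic parameter} is an isobaric sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_l$, $l\ge0$, of distinct self-dual cuspidal representations of general linear groups such that each $L(s,\Pi_i,\wedge^2)$ has a pole at $s=1$. For a quadratic character $\mu$, let $\mu[d]$ denote $\mu\circ\det$ on $\GL_d$. We say that $\pi$ has parameter $\Psi$ if their Satake parameters agree almost everywhere.

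\begin{theorem}\label{main}
Let $\pi$ be any irreducible cuspidal automorphic representation of $G(\A)$.
\begin{enumerate}
\item The period $B$ vanishes on $\pi$ unless $\pi$ has a parameter
\[
\Psi=\Pi\boxplus\big(\boxplus_{\mu\in\mathcal X}\,\mu[2]\big),\qquad \Pi\text{ generic},\quad\mathcal X\subset\{1,\chi\}.
\]
\item Suppose that $\pi$ has such a parameter. Then the local integrals below exist, and the following holds for every decomposable $\phi\in\pi$ spherical outside $\Sigma$.

If $\mathcal X=\emptyset$, then
\begin{equation}\label{f0}
|B(\phi)|^2=2^{-l}\,\frac{\Delta_n\,L(\frac12,\Pi)\,L(\frac12,\Pi\otimes\chi)}{L(1,\Pi,\Sym^2)\,L(1,\chi)^2}\;\cI_R(\phi,\phi).
\end{equation}
If $\mathcal X=\{\mu\}$, then
\begin{equation}\label{f1}
|B(\phi)|^2=2^{1-l}\,\frac{\Delta_n\,L(\frac12,\Pi\otimes\mu\chi)}{L(1,\Pi,\Sym^2)\,L(\frac32,\Pi\otimes\mu)\,\zeta(2)}\;\cI_S(\phi,\phi).
\end{equation}
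If $\mathcal X=\{1,\chi\}$, then
\begin{equation}\label{f2}
|B(\phi)|^2=\frac{2^{2-l-|\Sigma|}\,\Delta_n\;\cI_S(\phi,\phi)}{L(1,\Pi,\Sym^2)\,L(\frac32,\Pi)\,L(\frac32,\Pi\otimes\chi)\,\zeta(2)^2\,L(1,\chi)\,L(2,\chi)}.
\end{equation}
In the last two cases $\cP_S$ is $D(\A)$-invariant on $\pi$, so the Bessel periods for all non-trivial characters of $[D]$ vanish.
\end{enumerate}
\end{theorem}

\begin{Remark}
For tempered $\pi_v$ our integral over $R_v$ is Liu's $\alpha_v$. Indeed his regularization is continuous on smooth tempered functions, and the truncations converge in that space. For the other components that occur when $\mathcal X=\emptyset$, it is the analytic continuation of $\alpha_v$, by \eqref{cont} below. By \cite[Theorem 2.2]{Liu}, \eqref{f0} is therefore Liu's formula; one factor $L(1,\chi)^{-1}$ is his Haar measure constant. Both assertions of \cite[Theorem 1]{FM1} follow.
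\end{Remark}

\begin{Remark}
For split $G$, assertion (1) is essentially in \cite{JS2}. For $n=2$, \eqref{f1} and \eqref{f2} concern the Saito--Kurokawa and Howe--Piatetski-Shapiro packets, which are treated in \cite{Qi} with a different regularization.
\end{Remark}

\begin{Remark}
We use the endoscopic classification \cite{Ar,Is} and its consequence \cite{GI}, for generic parameters only. Assertion (2) thus rests on the same foundations as these works. Twisting by the spinor norm extends the theorem to quadratic characters of $[D]$. We prove no general formula for characters of higher order.
\end{Remark}

The following consequence is the criterion predicted by \cite[Conjecture 9.1]{GGP} for these representations.

\begin{corollary}\label{cor}
In Theorem \ref{main}(2), let $\mathcal X\neq\emptyset$. Then $B\not\equiv0$ on $\pi$ if and only if $\operatorname{Hom}_{R_v}(\pi_v,\psi_R)\ne0$ for all $v$ and, when $\mathcal X=\{\mu\}$, also $L(\frac12,\Pi\otimes\mu\chi)\ne0$.
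\end{corollary}

We outline the proof. A representation with $B\not\equiv0$ is the end of a chain of cuspidal theta lifts
\[
\SO_{2m+1}\longrightarrow\Mp_{2r}\longrightarrow G,\qquad r-m,\ n-r\in\{0,1\},
\]
which starts from a generic representation. The four possibilities give the four sets $\mathcal X$. We transport a period formula along each arrow by the Rallis inner product formula and a local pull-back identity. This is the method of \cite{FM1}, which we make work without temperedness.

At the start of the chain we need the Lapid--Mao formula \cite{LM1} for split $\SO_{2m+1}$. The metaplectic formula of \cite{LM3} does not supply it, since that formula has archimedean hypotheses and gives no information when the central value vanishes. We prove what we need by descent, along the lines of \cite{LM2}, and evaluate the local constant as a limit of Plancherel densities. This kind of limit is due to Beuzart-Plessis \cite{BP1}. Lapid, Mao and Morimoto \cite{LMM} use it at archimedean places for symplectic groups, extending the formal degree argument of \cite{ILM}.

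\subsection{Organization of the paper}
Section \ref{s2} reduces Theorem \ref{main} to the Whittaker formula, which is proved in Section \ref{s3}. Section \ref{s4} contains the proof of Corollary \ref{cor}.

\section{Reduction to a formula for Whittaker periods}\label{s2}

\subsection{Set up}
Let $\SO_{2m+1}=\SO(\mathbb H^m\oplus Fe)$. Formula \eqref{bessel} defines a maximal unipotent subgroup $N$ of it and a generic character $\psi_N$. On the metaplectic group $\Mp_{2r}$, let $N$ be the standard maximal unipotent subgroup. As in \cite{FM1}, let
\[
\psi_N(m(u)v(b))=\psi(u_{1,2}+\dots+u_{r-1,r}+\lambda b_{r,r}/2),
\]
where $m(u)$ lies in the Siegel Levi subgroup and $v(b)$ in the unipotent radical.

We say that $\pi$ \emph{has constant $\kappa$ for $Q$} if $\cP_Q(\phi)\overline{\cP_Q(\phi')}=\kappa\,\cI_Q(\phi,\phi')$ for all decomposable $\phi,\phi'$ spherical outside $\Sigma$.

\begin{theorem}\label{whit}
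An irreducible cuspidal representation of $\SO_{2m+1}(\A)$ with generic parameter $\Pi$ has constant $2^{-l}\Delta_m/L(1,\Pi,\Sym^2)$ for $N$.
\end{theorem}

We assume this for the rest of the section. First we show that the unipotent integrals always exist. At an archimedean place, let $\mathcal U_d$ be the Fr\'echet space of smooth functions all of whose two-sided derivatives are $O(\|g\|^d)$.

\begin{lemma}\label{reg}
Let $Q$ be $S$ or one of the groups $N$. If $v$ is archimedean, $\int^*_{Q_v}$ exists and is continuous on each $\mathcal U_d$. If $v$ is finite, then on functions bi-invariant under a given compact open subgroup it equals the integral over any sufficiently large compact open subgroup of $Q_v$.
\end{lemma}

\begin{proof}
There is an $\mathfrak{sl}_2$-triple with even weights such that $\mathfrak q=\operatorname{Lie}Q$ is the sum of the positive weight spaces, and $\psi_Q(\exp X)=\psi(\operatorname{tr}fX)$ for its member $f$ of weight $-2$.

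Let $v$ be archimedean and let $\delta$ be the distribution $\Phi\mapsto\int_{Q_v}\Phi\psi_Q^{-1}$. Let $\mathcal M$ be the span of the right derivatives of the $p\delta$, with $p$ a polynomial on the real variety $Q_v$. A left derivative is a combination of right derivatives with polynomial coefficients, so $\mathcal M$ is a module under left derivatives. Under $\mathfrak q$ it is the tensor product of $\{p\delta\}$ with the space of transversal right derivatives. Hence $\mathfrak q$, shifted by its character, acts locally nilpotently, and its eigenvectors are the right derivatives of $\delta$.

By Skryabin's theorem \cite{Sk}, a module on which this shifted action is locally nilpotent is generated by its eigenvectors. So $\|g\|^2\delta$ is a sum of two-sided derivatives of $\delta$. That is, $\delta(\Phi)=\delta(\mathbf D(\|g\|^{-2}\Phi))$ for a combination $\mathbf D$ of two-sided derivatives. The operator on the right maps $\mathcal U_d$ continuously to $\mathcal U_{d-2}$. Iterating it extends $\delta$ continuously to every $\mathcal U_d$. Finally, the truncations of $\Phi\in\mathcal U_d$ converge to $\Phi$ in $\mathcal U_{d+1}$.

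For finite $v$ this is the stable integral of \cite{LM1,Liu}. We give a proof with the compact groups of \cite{MW}. Let $\Lambda$ be a small graded lattice in the Lie algebra. Let $K_j$ be the conjugate of $\exp(\varpi^j\Lambda)$ by the element acting as $\varpi^{-ij}$ in weight $i$. For large $j$, $\psi(\operatorname{tr}fX)$ is a character of $K_j$. Moreover $K_j$ is the product of $K_j\cap Q_v$ and an arbitrarily small subgroup on which this character is trivial. We may thus replace $\Phi$ by its two-sided average over $K_j$ against the character.

That average vanishes at $q\in Q_v$ unless $q$ intertwines the character. In that case, after undoing the conjugation, $q(f+X_1)=(f+X_2)q$ with $\|X_i\|\ll|\varpi|^j$. Since $\operatorname{ad}f$ is injective on matrices of positive weight, $\|q-1\|\ll|\varpi|^j\|q\|$. For fixed large $j$ this confines $q$ to a compact set.
\end{proof}

Let $x_1\ge x_2\ge\dots\ge0$ be the logarithmic Cartan coordinates of $g$, padded with zeros up to the rank, and let $\Xi$ be Harish-Chandra's function. A local representation has \emph{exponent $<c$} if its matrix coefficients are $O(\Xi(g)e^{\eta\sum x_i})$ for some $\eta<c$. For a quadratic space $V'$ of dimension $2m+1$, let $\chi_{V'}$ be the character attached to $(-1)^m\det V'$. It is trivial for $V$ and equals $\chi$ for $\mathbb H^m\oplus Fe$.

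We define theta lifts by $\theta(\varphi,\phi)=\int\Theta(\varphi)\,\overline\phi$, where $\Theta(\varphi)$ is the theta kernel of the Weil representation $\omega$ attached to $\psi$. An extension of a representation from $\SO(V')$ to $\mathrm O(V')$ is a family of signs $\varepsilon=(\varepsilon_v)$ with product $1$. We use the following known facts.

\begin{itemize}
\item[(A)] \cite{Ar,Is,GI} The local components of a cuspidal representation of $\SO(V')$ or $\Mp_{2r}$ with generic parameter have exponent $<\frac12$. On $\SO_{2m+1}$ there is exactly one irreducible space of cusp forms with a given generic parameter whose local components are all generic.
\item[(B)] \cite{JS2} The first non-zero lift of an irreducible cuspidal representation in a Witt tower is irreducible and cuspidal, and lifting it back gives the original space. Parameters on $\Mp_{2r}$ are normalized as follows. Suppose $\pi'$ on $\mathrm O(V')$ corresponds to $\sigma$, and the ranks differ by $d\ge0$. Of the two parameters $\Psi(\pi')$ and $\Psi(\sigma)\otimes\chi_{V'}$, the larger is the sum of the smaller and $1[2d]$.
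\item[(C)] \cite[Theorem 1.1]{GJS}, \cite[\S9]{Ya} Let $\pi$ be cuspidal on $G$. If $L(s,\pi)$ has a pole at $\frac32$, some extension of $\pi$ has a non-zero lift to $\Mp_{2n-2}$. If $L(\frac12,\pi)\ne0$, the same holds for $\Mp_{2n}$. If $\sigma$ is cuspidal on $\Mp_{2r}$ and $L(s,\Psi(\sigma)\otimes\chi)$ has a pole at $\frac32$, then $\sigma$ has a non-zero lift to some $\mathrm O(V')$ with $\dim V'=2r-1$ and $\chi_{V'}=\chi$.
\end{itemize}

The Satake eigenvalues of a generic parameter have absolute value less than $q_v^{1/2}$, by Jacquet and Shalika. Together with (B), this locates the first occurrence in each case below.

\subsection{Rallis inner product formula}
Let $V_0$ be $0$ or $V_E$, and $L=Fe\oplus V_0$. We lift from $G_1$ to $G_2$ in two situations:
\begin{align*}
&(\mathrm O,V_0):&&G_1=\SO(\mathbb H^{r-1}\oplus L),&&G_2=\Mp_{2r},&&Q_1=N\text{ or }R,&&Q_2=N;\\
&(\mathrm M,V_0):&&G_1=\Mp_{2r},&&G_2=\SO(\mathbb H^r\oplus L),&&Q_1=N,&&Q_2=N\text{ or }S.
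\end{align*}
Let $k$ and $k+s_0$ be the ranks of $G_1$ and $G_2$. Thus $s_0=0$ for $(\mathrm O,V_E)$ and $(\mathrm M,0)$, and $s_0=1$ for $(\mathrm O,0)$ and $(\mathrm M,V_E)$. In case $(\mathrm O,0)$ we fix an extension $\varepsilon$, and use only those $\varphi$ on which each local $-1$ acts by $\varepsilon_v$.

Let $\pi_1$ be irreducible and cuspidal on $G_1$, and let $\pi_2$ be its lift. Let $\Psi_1$ be the parameter of $\pi_1$, twisted by $\chi$ in case $(\mathrm M,0)$. Consider the hypothesis
\begin{itemize}
\item[(H)] The earlier lifts of $\pi_1$ in the tower vanish, its local components have exponent $<s_0+\frac12$, and $L(s,\Psi_1)$ is holomorphic at $s_0+\frac12$.
\end{itemize}
Under (H), the Rallis inner product formula \cite{GQT}, \cite[\S10]{Ya} reads
\begin{equation}\label{rallis}
\begin{gathered}
\langle\theta(\varphi,\phi),\theta(\varphi',\phi')\rangle=C\int_{G_{1,\Sigma}}\langle\omega(g)\varphi,\varphi'\rangle\,\overline{\langle\pi_1(g)\phi,\phi'\rangle}\,dg,\\
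C=\frac{2^{s_0}L(s_0+\frac12,\Psi_1)}{\Delta_k\prod_{j=1}^k\zeta(2s_0+2j)}.
\end{gathered}
\end{equation}
For the full orthogonal group the power of $2$ is $2^{s_0-1}$, and passing to $\SO$ doubles it; compare \cite[Theorem 3]{FM1}. In case $(\mathrm O,V_E)$ no condition on $\varphi$ is needed. Indeed, by dichotomy \cite{AB,GS} only one family of signs contributes to either side. If its product is $-1$, then $\pi_2=0$, and $C=0$ by (C).

Let $x_i$ and $y_j$ be the Cartan coordinates on the orthogonal and metaplectic groups. The Schr\"odinger model gives
\begin{equation}\label{weil}
|\langle\omega(g_1,g_2)\varphi,\varphi'\rangle|\ll\exp\Big(-\sum_{i,j}\max(x_i,y_j)-\tfrac12\sum_jy_j\Big),
\end{equation}
with a constant bounded by continuous seminorms of $\varphi$ and $\varphi'$. The right side is at most its value $\Xi_\omega(g_1)$ at $g_2=1$. In rank $k$, up to polynomial factors, $\Xi$ is $e^{-\sum(k-i+1/2)x_i}$ or $e^{-\sum(k-j+1)y_j}$, and the Haar density is at most $\Xi^{-2}$. So under (H) the matrix coefficients of $\pi_{1,v}$ are integrable against $\Xi_\omega$.

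\subsection{Pull-back of periods}
The global computation below goes back to Furusawa \cite{Fu}; see also \cite{JS2,HK}. Local counterparts appear in \cite{GZ,Liu,FM1}.

Let $\mathcal V$ be the standard module of $G_1$. Realize $\omega$ on Schwartz functions on $\mathcal V^r$. They are scalar valued in case (O). In case (M) they take values in the Heisenberg--Weil representation $\omega_L$ of $L\otimes\mathcal V$. Let $\Gr(x)$ be the Gram matrix of $x$. The group $Q_2$ is generated by the following elements.
\begin{itemize}
\item Upper unipotent matrices $u\in U_r\subset\GL_r$. They act by $\varphi(xu)$ and have character $\psi(\sum u_{i,i+1})$.
\item Matrices $b$, symmetric in case (O) and alternating in case (M). They act by $\psi(\frac12\operatorname{tr}b\,\Gr(x))$ and have character $\psi(\frac12\operatorname{tr}b\,T_0)$. Here $T_0=\operatorname{diag}(0,\dots,0,\lambda)$ in case (O), and $T_0=0$ in case (M).
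\item In case (M), tuples $(l_i)\in L^r$. They act on $\varphi(x)$ by the Heisenberg element $\sum l_i\otimes x_i$ and have character $\psi((l_r,e))$.
\end{itemize}
Call a local $\varphi$ \emph{regular} if it has compact support in the set of linearly independent tuples.

\begin{lemma}\label{supp}
A local $(Q_2,\psi_{Q_2})$-equivariant linear form $T$ on $\omega$ that vanishes on regular vectors is zero. This remains true when $\mathcal V$ is replaced by any non-degenerate space of the same kind. In particular $T=0$ if the Witt index of $\mathcal V_v$ is less than $r-1$ in case $(\mathrm O)$, or less than $r$ in case $(\mathrm M)$.
\end{lemma}

\begin{proof}
The action of $b$ shows that $T$ is supported on $\Gr(x)=T_0$. So the last assertion follows from the others. Suppose that the support is non-empty. Choose a point of it for which the first index $i$ with $x_i\in\langle x_1,\dots,x_{i-1}\rangle$ is maximal. In case (O) the Gram condition forces $i<r$. Near this point there are smooth functions $c_j(x_1,\dots,x_i)$ such that $y=x_i-\sum_{j<i}c_jx_j$ vanishes on the support.

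For $i<r$ consider the substitution $x_{i+1}\mapsto x_{i+1}+ay$. For $i=r$ consider the Heisenberg element $ae\otimes y$. At each $x$ this is the action of an element of $Q_2$, with character $\psi(a)$ or $\psi(\lambda a)$. On the support it fixes the point and the fibre. At a finite place this forces $T=0$ near the point. At an archimedean place, a suitable derivative $\partial$ in $a$ satisfies $T\circ\partial=cT$ with $c\neq0$, while $\partial^M\varphi$ vanishes to order $M$ on the support. Again $T=0$ near the point, a contradiction.
\end{proof}

In case (O) put $x^0=(\pm e_1,\dots,\pm e_{r-1},e)$. In case (M) let $x^0$ be the standard basis of the Lagrangian flag fixed by $N$, multiplied by signs. In both cases the signs alternate and the last one is $+$. In case (O) let $\ell$ be the identity. In case (M) let $\ell$ be evaluation at $(0,\dots,0,e)$ in the Schr\"odinger model $\mathcal S(L^r)$ of $\omega_L$, so that $\sum l_i\otimes x_i^0$ acts on $\ell$ by $\psi((l_r,e))$. Define, locally or adelically,
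\[
F_\varphi(g)=\int_{U_r}\ell\big((\omega(g)\varphi)(x^0u)\big)\,\psi_{Q_2}(u)^{-1}\,du,\qquad g\in G_1 .
\]
The stabilizer $Q_1'$ of $x^0$ lies in $Q_1$, and $Q_1x^0=x^0U_r$. By the choice of signs, $F_\varphi$ is left $(Q_1,\psi_{Q_1})$-equivariant.

By Witt's theorem, the independent tuples with Gram matrix $T_0$ form $\nu$ orbits under $G_1$. Here $\nu=2$ in case $(\mathrm O,0)$, with representatives $\pm x^0$, and $\nu=1$ otherwise. The orbits are closed submanifolds of the set of independent tuples. Hence, as $\varphi$ runs over regular vectors, $\overline{F_\varphi}$ runs over exactly the functions
\begin{equation}\label{eta}
g\mapsto\int_{Q_1}\xi(qg)\,\psi_{Q_1}(q)\,dq,\qquad\xi\in C_c^\infty(G_{1,v}),
\end{equation}
with $\xi$ genuine in case (M).

For $v\notin\Sigma$ and the spherical $\varphi$, the function $F_\varphi$ is supported on $Q_1K_v$, and $F_\varphi(1)=1$. To see this, use the Iwasawa decomposition, with split torus coordinates $t_i$. The support of $\varphi$ gives $|t_i|\ge1$. The integrals over $u_{i,i+1}$, together with $\ell$ in case (M), give $|t_i|\le1$. The remaining component $h\in\SO(L)$ in case (O) has $h^{-1}e$ integral, so it lies in $\SO(V_0)K_v$.

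Put $c_0=L(1,\chi)/\Delta_n$ in case $(\mathrm O,V_E)$, and $c_0=1/\Delta_k$ otherwise.

\begin{proposition}\label{pull}
Let $\varphi,\varphi'$ be regular in $\Sigma$ and spherical outside, and let $\xi,\xi'$ correspond to them by \eqref{eta}. Then
\begin{equation}\label{pg}
\cP_{Q_2}(\theta(\varphi,\phi))=\nu c_0\,\overline{\cP_{Q_1}(\pi_1(\xi)\phi)} .
\end{equation}
Under $(\mathrm H)$, the local integrals over $Q_1$ exist for $\pi_1$, and
\begin{equation}\label{pl}
\cI_{Q_2}(\theta(\varphi,\phi),\theta(\varphi',\phi'))=\nu^{|\Sigma|}C\;\overline{\cI_{Q_1}(\pi_1(\xi)\phi,\pi_1(\xi')\phi')} .
\end{equation}
\end{proposition}

\begin{proof}
Integrate the theta kernel over $[Q_2]$. The variable $b$ selects the rational tuples with Gram matrix $T_0$, and these are independent because $\varphi$ is regular. The variables $l_i$ select the term $\ell$ of the theta series of $\omega_L$. The sum over $Q_1'(F)\backslash Q_1(F)$ unfolds the integral over $[U_r]$. The result is $\nu\sum_{Q_1(F)\backslash G_1(F)}F_\varphi(\gamma g)$. Pairing it with $\phi$ and using the unramified computation gives \eqref{pg}.

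Now work at $v\in\Sigma$. The function $q\mapsto\langle\omega(q)\varphi,\varphi'\rangle$ on $Q_2$ has compact support in $u$. It decreases rapidly in $b$ and in $(l_i)$, since on independent tuples $\Gr$ is a submersion and $(l_i)\mapsto\sum l_i\otimes x_i$ is injective. So it is integrable. Fourier inversion in $b$, and then in $(l_i)$, gives
\begin{align*}
K(g)&:=\int_{Q_2}\langle\omega(g,q)\varphi,\varphi'\rangle\,\psi_{Q_2}(q)^{-1}dq
=\nu\int_{Q_1'\backslash G_1}F_\varphi(xg)\,\overline{\ell((\omega(x)\varphi')(x^0))}\,dx\\
&\phantom{:}=\nu\int_{Q_1\backslash G_1}F_\varphi(xg)\,\overline{F_{\varphi'}(x)}\,dx .
\end{align*}
The measure on the fibre of $\Gr$ comes from an invariant $F$-rational form. So it is the quotient measure, up to constants whose product over $\Sigma$ is $1$; we omit them. By \eqref{eta}, for $\Phi\in C_c^\infty(G_{1,v})$,
\begin{equation}\label{kernel}
\int_{G_1}\overline K\,\Phi=\nu\int_{Q_1}\Big(\iint\Phi(x^{-1}qy)\,\xi(y)\,\overline{\xi'(x)}\,dx\,dy\Big)\psi_{Q_1}(q)^{-1}dq .
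\end{equation}

By \eqref{weil} and Lemma \ref{reg}, $K\ll\Xi_\omega$. We claim that
\begin{equation}\label{cont}
\Big|\int_{Q_1}\Phi\,\psi_{Q_1}^{-1}\Big|\ll\sum_{\mathbf D}\int_{G_1}|\mathbf D\Phi|\,\Xi_\omega ,
\end{equation}
where $\mathbf D$ runs over finitely many two-sided derivatives. At a finite place there are no derivatives, and the constant depends on the level of $\Phi$; there it suffices to take for $\xi=\xi'$ an idempotent fixing $\Phi$. At an archimedean place, the uniform boundedness principle bounds $K/\Xi_\omega$ by $C^M$-norms of $\xi$ and $\xi'$, for fixed supports and some $M$. The Dirac measure is a finite sum of derivatives of compactly supported $C^M$-functions, so \eqref{cont} follows.

If $\Phi$ is a matrix coefficient of $\pi_{1,v}$, its truncations converge to it in the seminorms of \eqref{cont}. Hence $\int^*_{Q_1}$ exists, and \eqref{kernel} holds for $\Phi$ with $\int^*_{Q_1}$ on the right. Finally, replace $\varphi$ by $\omega(q)\varphi$ in \eqref{rallis} and apply $\int^*_{Q_2}$. By \eqref{weil} and Lemma \ref{reg}, this commutes with the integral over $G_1$. Now \eqref{kernel} gives \eqref{pl}.
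\end{proof}

\begin{proposition}\label{transfer}
Assume $(\mathrm H)$, and let $\kappa_1,\kappa_2$ be real numbers with
\[
\nu^2c_0^2\,\kappa_1=\nu^{|\Sigma|}C\,\kappa_2 .
\]
If $\pi_2$ is zero or has constant $\kappa_2$ for $Q_2$, then $\pi_1$ has constant $\kappa_1$ for $Q_1$. Conversely, if $\pi_1$ has constant $\kappa_1$, then $\pi_2$ has constant $\kappa_2$.
\end{proposition}

\begin{proof}
By Proposition \ref{pull}, the identity on the vectors $\theta(\varphi,\phi)$ with $\varphi$ regular is equivalent to the identity on the vectors $\pi_1(\xi)\phi$. The latter vectors span, by Dixmier--Malliavin, which proves the first assertion. For the converse, the difference of the two sides is $Q_2$-equivariant in each $\varphi_v$ and each $\varphi_v'$. Lemma \ref{supp} therefore removes the regularity condition, one place and one variable at a time.
\end{proof}

\subsection{Whittaker periods on metaplectic groups}

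\begin{proposition}\label{meta}
Let $\sigma$ be an irreducible genuine cuspidal representation of $\Mp_{2r}(\A)$, $r\ge1$, and let $\Pi$ be a generic parameter.
\begin{enumerate}
\item If $\sigma$ has parameter $\Pi$, it has constant
\[
2^{-l}\Delta_r\,L(\tfrac12,\Pi\otimes\chi)/L(1,\Pi,\Sym^2)
\]
for $N$.
\item If $\sigma$ has parameter $\Pi\boxplus\chi[2]$, its components have exponent $<\frac32$, and it has constant
\[
\frac{2^{1-l-|\Sigma|}\Delta_r}{L(1,\Pi,\Sym^2)\,L(\frac32,\Pi\otimes\chi)\,\zeta(2)}
\]
for $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Use the lift $(\mathrm M,0)$. By (A) and (B), hypothesis (H) holds, and the lift is either zero or irreducible cuspidal with parameter $\Pi\otimes\chi$. Since $C/c_0^2=L(\frac12,\Pi\otimes\chi)$, the claim follows from Theorem \ref{whit} and Proposition \ref{transfer}.

(2) By (C) and (B), $\sigma$ is the lift of a cuspidal representation $\pi_0$ of some $\mathrm O(V')$, with parameter $\Pi\otimes\chi$. Here $\dim V'=2r-1$ and $\chi_{V'}=\chi$. Formulas \eqref{rallis} and \eqref{weil} hold whether or not $V'$ is split. In \eqref{weil} use $\max(x_i,y_j)\ge x_i$ for $j>i$, and $\max(x_i,y_j)\ge y_j$ for $j\le i$. This gives the bound
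\[
e^{-\sum(r-i)x_i}\,e^{-\sum(r-j+1/2)y_j}.
\]
By (A), the first factor is integrable against the matrix coefficients of $\pi_{0,v}$. So the matrix coefficients of $\sigma_v$ are $O(\Xi\,e^{\frac12\sum y_j})$.

If $V'$ is not split, some $V'_v$ is not split. Then $\sigma_v$ is not $\psi_N$-generic, by Lemma \ref{supp}, and both $\cP_N$ and $\cI_N$ vanish. If $V'$ is split, we are in case $(\mathrm O,0)$, with
\[
\nu=2,\qquad c_0=\Delta_{r-1}^{-1},\qquad C=\frac{2\zeta(2)L(\frac32,\Pi\otimes\chi)}{\Delta_{r-1}\Delta_r}.
\]
Apply Theorem \ref{whit} and the converse part of Proposition \ref{transfer}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
(1) Suppose that $B\not\equiv0$. By \eqref{pg}, the lift of $\pi$ to $\Mp_{2n}$ is $\psi_N$-generic. Let $r\le n$ be minimal such that some extension of $\pi$ has a non-zero lift $\sigma$ to $\Mp_{2r}$. By (B), $\pi$ is the lift of $\sigma$, so $r\ge n-1$ by Lemma \ref{supp}. Moreover $\sigma$ is $\psi_N$-generic. For $r=n$ we have just seen this, since only one extension contributes. For $r=n-1$ it follows from Lemma \ref{supp} and \eqref{pg} in case $(\mathrm M,V_E)$.

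Repeat the argument for $\sigma$, using the lifts $(\mathrm M,0)$ and $(\mathrm O,0)$. It shows that $\sigma$ is the lift of a generic cuspidal representation of $\SO_{2m+1}$, with $m\in\{r-1,r\}$. That representation has a generic parameter \cite{CKPSS,GRS}, which we write as $\Pi\otimes\chi$. By (B), $\pi$ has the asserted parameter, with $\chi\in\mathcal X$ exactly when $m<r$, and $1\in\mathcal X$ exactly when $r<n$.

(2) Let $\mathcal X=\emptyset$. The lift $(\mathrm O,V_E)$ satisfies (H), and it is zero or irreducible cuspidal with parameter $\Pi$. We have $C/c_0^2=L(\frac12,\Pi)/L(1,\chi)^2$. So \eqref{f0} follows from Propositions \ref{meta}(1) and \ref{transfer}.

Let $\mathcal X\neq\emptyset$. The composite of $\chi$ with the spinor norm is trivial on $R(\A)$, and twisting by it replaces $\Psi$ by $\Psi\otimes\chi$. We may therefore assume that $1\in\mathcal X$. Write $\Psi=\Psi'\boxplus1[2]$. Then $L(s,\Psi)$ has a pole at $\frac32$. By (C) and (B), $\pi$ is the lift $(\mathrm M,V_E)$ of a cuspidal representation $\sigma$ of $\Mp_{2n-2}$ with parameter $\Psi'$. Hypothesis (H) holds by (A) and Proposition \ref{meta}(2). Let $\kappa_1$ be the constant of $\sigma$ given by Proposition \ref{meta}. By Proposition \ref{transfer}, $\pi$ has constant
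\[
\kappa_2=\frac{\Delta_n\,\kappa_1}{2\,\Delta_{n-1}\,\zeta(2)\,L(\frac32,\Psi')}
\]
for $S$.

The group $D$ acts only through $\omega_L$ and fixes $\ell$, so it does not change $F_\varphi$. By \eqref{pg} and Lemma \ref{supp}, applied for all large $\Sigma$, the form $\cP_S$ is $D(\A)$-invariant on $\pi$. As $[D]$ has volume $2$, we get $|B(\phi)|^2=4\kappa_2\,\cI_S(\phi,\phi)$. This is \eqref{f1} or \eqref{f2}, because $L(\frac32,\chi[2])=L(1,\chi)L(2,\chi)$. \qed

\section{Proof of the formula for Whittaker periods}\label{s3}

In this section $G=\SO_{2m+1}$. We take $m\ge1$, the case $m=0$ being trivial. If some component of $\pi$ is not generic, both $\cP_N$ and $\cI_N$ vanish. By (A) we may therefore assume that $\pi$ is the descent of $\Pi$. All generic characters of $[N]$ are conjugate under the rational torus, so we are free to choose coordinates.

\subsection{The descent}
Let $H=\SO_{4m}$ be the group of the space with basis $u_i$ $(|i|<m)$ and $v_j$ $(|j|\le m)$, whose non-zero pairings are
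\[
(v_j,v_{-j})=(-1)^j,\qquad(u_i,u_{-i})=-(-1)^i .
\]
The group $G$ acts on the span of the $v_j$. Identify $\operatorname{Lie}H$ with the exterior square, graded by the sum of the indices. Let $N$ be generated by the $v_j\wedge v_{j'}$ of positive degree. Let $U$ be generated by the $u_i\wedge u_{i'}$ of positive degree and the $u_i\wedge v_j$ with $i>0$.

Let $f_0$ lower each index by one. Let $f'$ send $v_m$ to $u_{m-1}$, send $u_{1-m}$ to $-v_{-m}$, and kill the other basis vectors. Put $f_c=f_0+cf'$ and $\psi_c(\exp X)=\psi(\frac12\operatorname{tr}f_cX)$. On $UN$ this is a character independent of $c$. We take $\psi_N=\psi_0|_N$.

Put $w_j=v_j+u_j$, with $u_m=0$. Then $w_m,\dots,w_{1-m}$ is a basis of a Lagrangian $X$, on which $f_1$ acts as the shift. Let $P$ be the stabilizer of $X$, and $N_H$ the maximal unipotent subgroup fixing the flag of this basis. The character $\psi_1$ of $N_H$ is trivial on the unipotent radical $N_P$ of $P$ and generic on $\GL(X)$.

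The $u_i$ $(i>0)$, the $v_j$ $(j<0)$ and $v_0-u_0$ span a Lagrangian $X^-$ opposite to $X$. It determines a Levi subgroup $\GL_{2m}$ of $P$. Let $U^-=\exp(\sum_{i>0}u_i\wedge X^-)\subset U$. In the basis dual to that of $X$, it consists of the alternating $2m\times2m$ matrices whose upper left block of size $m+1$ is zero. For a left $(N_H,\psi_1)$-equivariant function $W$ put
\[
\cA(W)(g)=\int_{U^-}W(ug)\,\psi_0(u)^{-1}\,du,\qquad g\in G .
\]
An element of $U^-(F)$ on which $\psi_0$ is trivial carries the basis
\[
v_m,\dots,v_1,\ v_0+u_0,\ u_{-1},\dots,u_{1-m}
\]
to that of $X$. Conjugation by it gives the usual coordinates of \cite{So,GRS}. It also shows that, for $t$ in the diagonal torus of $G$,
\begin{equation}\label{torus}
\cA(W)(t)=|\det t|^{1-m}\int_{U^-}W(\operatorname{diag}(t,1_m)u)\,\psi_0(u)^{-1}du ,
\end{equation}
where $t=(t_1,\dots,t_m)$ and $\det t=\prod t_i$.

Let $a(h)=(a_1,\dots,a_{2m})$ be the Iwasawa torus component of $h\in H_v$, and put $\beta(h)=\max(1,|a_1/a_2|,\dots,|a_{2m-1}/a_{2m}|)$.

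\begin{lemma}\label{decay}
On $U^-_v$ we have $\|u\|\ll\beta(u)^M$ for some $M$, with implied constant $1$ for $v\notin\Sigma$. Hence $\cA(W)$ converges absolutely when $W$ has uniform moderate growth, and $\cA(W)(1)=W(1)$ for spherical $W$ outside $\Sigma$.
\end{lemma}

\begin{proof}
Let $x$ be the matrix of $u$. The number $D_j=|a_1\cdots a_j|^{-1}$ is comparable to the largest minor of the first $j$ rows of $x$, the empty minor included. The square of a non-zero minor of the first $m+1$ rows is a principal minor of $x$. So $D_{m+1}^2\ll D_{2m}$. From $|a_{j+1}|^{-1}\le\beta|a_j|^{-1}$ we get $D_{2m}\le\beta^{M'}D_{m+1}^{2m/(m+1)}$. Thus $D_{2m}$, which dominates the entries of $x$, is $O(\beta^{M'(m+1)})$.

By equivariance, $W(h)$ is bounded by a fixed power of $\|h\|$ times any negative power of $\beta(h)$. A spherical $W$ vanishes where $\beta>1$. The remaining assertions follow.
\end{proof}

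Let $E(s)$ be an Eisenstein series on $H$ induced from $\Pi|\det|^s$, for a decomposable section spherical outside $\Sigma$. Let $W_s=\prod W_{v,s}$ be the Whittaker coefficient of the section along $\GL_{2m}$, with $W_{v,s}(1)=1$ for $v\notin\Sigma$. Let $MW_s(h)=\int_{N_P}W_s(wnh)\,dn$. Here $w\in H(F)$ exchanges $X$ and $X^-$ and preserves the Whittaker datum of $\GL_{2m}$. We use the following results of \cite{GRS,So,JS1}.

The residue $\cE=\lim_{s\to1/2}(s-\frac12)^lE(s)$ is square integrable. The functions $\cE^U(g)=\int_{[U]}\cE(ug)\psi_0(u)^{-1}du$ span $\pi$, which is globally generic. For $\phi\in\pi$ spherical outside $\Sigma$,
\begin{equation}\label{rs}
\langle E(s)^U,\phi\rangle=\frac{L(s+\frac12,\Pi\times\Pi)}{\Delta_m\,L(2s+1,\Pi,\wedge^2)}\int_{N_\Sigma\backslash G_\Sigma}\cA(W_{\Sigma,s})(g)\,\overline{\cP_N(\pi(g)\phi)}\,dg .
\end{equation}

The constant term of $E(s)$ along $P$ has one term for each subset $I$ of $\{1,\dots,l\}$. The Whittaker coefficient of that term has a pole of order at most $|I|$ at $\frac12$. So only the full set contributes to the $(N_H,\psi_1)$-coefficient $\cE^{N_H}$ of $\cE$. Put $L^*=\lim_{s\to1}(s-1)^lL(s,\Pi,\wedge^2)$. The Gindikin--Karpelevich formula gives, on $H_\Sigma$,
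\begin{equation}\label{ct}
\cE^{N_H}=\frac{2^{-l}L^*}{L(2,\Pi,\wedge^2)}\,MW_{\Sigma,1/2}.
\end{equation}

\subsection{The Whittaker period of the descent}
The next formula is a form of the computation in \cite{GRS}. Its metaplectic analogue is in \cite{LM2}.

\begin{proposition}\label{wd}
If $\cE^{N_H}\not\equiv0$, then $\cP_N(\cE^U)=\cA(\cE^{N_H})(1)$, the integral being adelic. There is a section for which both sides are non-zero.
\end{proposition}

\begin{proof}
At a place outside $\Sigma$, the form $\cE$ generates the unramified constituent of a representation induced from a character of a Levi subgroup $\GL_2^m$. By \cite{MW}, every nilpotent element supporting a Fourier coefficient of $\cE$ lies in the closure of the corresponding Richardson orbit, which has dimension $\dim H-4m$. The element $f_1$ supports a coefficient. It has Jordan type $[2m,2m]$, so its orbit has this same dimension and is the Richardson orbit.

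No other $f_c$ lies in the closure of this orbit. For $c\ne\pm1$ this is because $f_c^{2m}v_m=(1-c^2)v_{-m}\neq0$. The element $f_{-1}$ is conjugate to $f_1$ by the map $u_i\mapsto-u_i$, of determinant $-1$, so it lies in the other very even orbit.

For a set $\mathcal R$ of pairs $(i,j)$, consider the span of the $u_i\wedge u_{i'}$ and $v_j\wedge v_{j'}$ of positive degree and of the $u_i\wedge v_j$ with $(i,j)\in\mathcal R$. Suppose that $\mathcal R$ is stable under increasing either index, and that no two of its elements add up to $(1,0)$ or $(0,1)$. Then this span is the Lie algebra of a unipotent group on which $\psi_0$ is a character.

The group $UN$ corresponds to $\mathcal R=\{i>0\}$. Replace its elements $(i,j)$ with $i+j\le0$ by $(1-i,-j)$, one at a time, in the lexicographic order of $(i+j,i)$. Both conditions persist, because those of $(i-1,j)$, $(i,j-1)$, $(i-1,j+1)$ that belonged to $\mathcal R$ have been replaced earlier. At each step $\psi_0$ is non-trivial on the commutator of the two root groups, so the root exchange lemma \cite[Lemma 7.1]{GRS} applies. We end with $\mathcal R=\{i+j>0\}\setminus\{(1-m,m)\}$.

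Let $N^+$ be the group of all elements of positive degree, and $Y$ the part of $U^-$ of degree $\le0$. Expanding along the one missing root, we obtain
\[
\cP_N(\cE^U)=\int_{Y(\A)}\sum_{c\in F}\cE^{N^+,\psi_c}(y)\,dy=\int_{Y(\A)}\cE^{N^+,\psi_1}(y)\,dy ,
\]
as an iterated integral.

Let $h$ multiply each basis vector by twice its index. Let $Z$ act by $1$ on $X$ and by $-1$ on the $f_1$-stable Lagrangian $X'$ spanned by the $v_j-u_j$, $-m\le j<m$, where $u_{-m}=0$. Then $h-Z$ is neutral for $f_1$. So the part of the centralizer of $f_1$ of positive $h$-weight has positive $Z$-weight. In the terminology of \cite{GGKPS}, the pair $(h,f_1)$ dominates $(h+TZ,f_1)$ for $T>0$. For a large integer $T$ both gradings are even, and their unipotent groups are $N^+$ and $N_H$. For such pairs and a maximal orbit, the reduction theorem of \cite{GGKPS} states that
\[
\cE^{N^+,\psi_1}(y)=\int_{((N^+\cap N_H)\backslash N^+)(\A)}\cE^{N_H}(ny)\,\psi_1(n)^{-1}dn .
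\]

This quotient has the dimension of the positive part of $\wedge^2X'$, namely $(m-1)^2$. The group $U^-\cap N^+$ meets $N_H$ trivially and has dimension
\[
\tfrac32m(m-1)-\tfrac12(m-1)(m+2)=(m-1)^2 .
\]
Unipotent orbits on affine varieties are closed, so this group maps isomorphically onto the quotient. Since $U^-=(U^-\cap N^+)\times Y$, the formula follows from Fubini's theorem and Lemma \ref{decay}.

The formula is linear in the section, and $\cE^{N_H}\not\equiv0$ for some section by \eqref{ct}. So it holds for all sections. The last assertion follows because $\pi$ is globally generic.
\end{proof}

\subsection{Reduction to a local equality}
Fix $v\in\Sigma$, and identify representations of general linear groups with their Langlands parameters. Consider
\begin{equation}\label{tau}
\tau=\bigoplus_{i=1}^d\big(\delta_i|\cdot|^{z_i}\oplus\delta_i^\vee|\cdot|^{-z_i}\big)\oplus\tau_0,\qquad|\re z_i|<\tfrac12 ,
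\end{equation}
of dimension $2m$. Here the $\delta_i$ are irreducible and tempered, and $\tau_0$ is a sum of $l_0$ distinct irreducible symplectic parameters. Let $\pi(\tau)$ be induced from the $\delta_i|\det|^{z_i}$ and the generic discrete series with parameter $\tau_0$. Then $\Pi_v$ has the form \eqref{tau}, and $\pi_v$ is the generic direct summand of $\pi(\Pi_v)$ \cite{JS1,CKPSS}.

For a left $(N,\psi_N)$-equivariant function $\Phi$ on $G_v$ put
\[
J_\tau(\Phi)=\sum_i\int_{N\backslash G}\Phi(g)\int_N^*\langle\pi(\tau)(g^{-1}n)\phi_i,\phi_i^\vee\rangle\,\psi_N(n)^{-1}\,dn\,dg ,
\]
where $\phi_i$ and $\phi_i^\vee$ are dual $K$-finite bases. By Lemma \ref{reg} and the uniqueness of Whittaker functionals, the inner integral is a multiple of a product of two Jacquet integrals, and it is holomorphic in $z$.

For tempered $\tau'$, the local functional equation \cite{So,Ka}, together with \cite{CST}, reads
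\begin{equation}\label{fe}
\begin{gathered}
J_{\tau'}(\cA(MW_s))=\Gamma(s,\tau')\,J_{\tau'}(\cA(W_s)),\\
\Gamma(s,\tau')=c_v(s)\,\frac{\gamma(s+\frac12,\tau'\otimes\tau,\psi)}{\gamma(2s,\wedge^2\tau,\psi)} .
\end{gathered}
\end{equation}
Here $W_s$ is induced from $\tau|\det|^s$. The factor $c_v(s)=|a|_v^s|b|_v$, with $a,b\in F^\times$ independent of $v$, accounts for the choice of coordinates, of $w$ and of gauge forms. The other normalizing factors in \cite{Ka} are values of $\det\tau$, which is trivial.

\begin{proposition}\label{local}
For $\tau$ as in \eqref{tau}, both sides of the following equality converge, and
\[
\cA(MW_{1/2})(1)=c_v(\tfrac12)\,\epsilon(\tfrac12,\Sym^2\tau,\psi)\,J_\tau(\cA(W_{1/2})).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{whit}]
We have $\prod_{v\in\Sigma}c_v(\frac12)=1$, and $\epsilon(\frac12,\Pi,\Sym^2)=1$ by \cite{LR,La}. Choose a section with $\cP_N(\cE^U)\ne0$, and put $J=\prod_{v\in\Sigma}J_{\Pi_v}(\cA(W_{v,1/2}))$. By \eqref{ct} and Propositions \ref{wd} and \ref{local},
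\[
\cP_N(\cE^U)=\frac{2^{-l}L^*}{L(2,\Pi,\wedge^2)}\,J .
\]
So $J\ne0$ and $\cI_N\not\equiv0$. By local uniqueness, $\pi$ has some constant $\kappa$ for $N$. Expand $\cE^U$ in an orthonormal basis of $\pi$, and compute the coefficients by taking the leading term of \eqref{rs}. The integral there converges near $s=\frac12$, by \eqref{est} below. We obtain
\[
\cP_N(\cE^U)=\frac{L^*\,L(1,\Pi,\Sym^2)}{\Delta_m\,L(2,\Pi,\wedge^2)}\,\kappa J .
\]
Comparing the two expressions gives $\kappa=2^{-l}\Delta_m/L(1,\Pi,\Sym^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

\subsubsection{Estimates}
Put $\langle a\rangle=\prod\max(|a_i|,|a_i|^{-1})$, and let $\max|\re z_i|<\eta$. Let $\delta_G$ and $\delta_H$ be the modulus characters of the Borel subgroups. We use the standard bounds for Jacquet integrals \cite[Chapter 15]{Wa}, \cite[\S2]{BP2}, which are locally uniform in $z$ and $s$. They say that Whittaker functions of $\pi(\tau)^\vee$ are $O(\delta_G^{1/2}(t)\langle t\rangle^\eta)$, and that
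\begin{equation}\label{wb}
|W_s(h)|\ll\delta_H^{1/2}(a)\,|\det a|^{\re s}\langle a\rangle^\eta,\qquad a=a(h).
\end{equation}

The roots of $U^-$ are the $-\mathbf e_i-\mathbf e_j$ with $i<j$ and $j>m+1$. They form the inversion set of a Weyl element. By Gindikin--Karpelevich, $\int_{U^-}\delta_H^{1/2}(a)\prod|a_i|^{b_i}\,du$ therefore converges when all $b_i>0$. Also $|\det t|^{1-m}\delta_H^{1/2}(t)=\delta_G^{1/2}(t)|\det t|^{1/2}$. So \eqref{torus} gives
\begin{equation}\label{est}
|\cA(W_s)(tk)|\ll\delta_G^{1/2}(t)\,|\det t|^{\frac12+\re s}\langle t\rangle^\eta\qquad(\re s>\eta).
\end{equation}
The same holds for derivatives. Equivariance then gives rapid decay outside the chamber $|t_1|\le\dots\le|t_m|\le1$.

Taking $\eta<\frac12$, we see that $J_\tau(\cA(W_{1/2}))$ converges and is holomorphic in $z$. So is $\cA(MW_{1/2})(1)$, as $M$ converges for $\re s>\eta$. The root number is $\pm1$ and independent of $z$. \emph{It thus suffices to treat tempered multiplicity free $\tau$}, which fill a dense open set of the imaginary $z$.

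For tempered $\tau$ we extend \eqref{est} slightly across $\re s=0$. Let $\epsilon_0>0$ be small and $-\epsilon_0\le\re s\le1$. Consider the ratio of $|W_s(tu)|$ to $\delta_H^{1/2}(t\,a(u))|\det t|^{\re s}$, where $t$ stands for $\operatorname{diag}(t,1_m)$. By \eqref{wb} it is $O((\langle t\rangle\|u\|)^{M_1\epsilon_0})$. By Lemma \ref{decay} it is $O(\langle t\rangle^{M_2}\|u\|^{-1})$. The constants $M_1,M_2$ do not depend on $\epsilon_0$ or on the section.

Take the geometric mean of these two bounds, with weight $2M_1\epsilon_0$ on the second. It has a negative power of $\|u\|$, which makes the integral over $U^-$ converge, and a power $O(\epsilon_0)$ of $\langle t\rangle$. So for small $\epsilon_0$, \eqref{est} holds in this strip with $\eta=\frac14$. Hence, for $-\epsilon_0<\re s<1$, the function $\cA(W_s)$ lies in the Harish-Chandra Schwartz space of $(N,\psi_N)\backslash G$ and depends holomorphically on $s$.

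\subsubsection{Spectral expansion}
For $\Phi$ in that space, the Whittaker--Plancherel theorem (\cite[Chapter 15]{Wa}, \cite[\S6.3]{SV}; see also \cite[\S2.14]{BP1}) states that
\[
\Phi(1)=\int J_{\tau'}(\Phi)\,d\mu(\tau').
\]
The integral is over tempered parameters, and $d\mu$ is the Plancherel measure of $G$. The function $J_{\tau'}(\Phi)$ is continuous in both variables. It is compactly supported in $\tau'$ at finite places and rapidly decreasing at archimedean places, uniformly for $\Phi$ in bounded sets.

Use the coordinates $z_i=\sqrt{-1}\,t_i$ of \eqref{tau}, and let $d',l_0'$ be the invariants of the family containing $\tau'$. Then
\begin{equation}\label{planch}
d\mu(\tau')=2^{-l_0'}\Big|\lim_{s\to0}s^{-d'}\gamma(s,\Sym^2\tau',\psi)\Big|\,\frac{dt}{(2\pi)^{d'}} ,
\end{equation}
for the Chevalley gauge form on $G$. This is the formula of \cite{HII}. It follows from Harish-Chandra's Plancherel formula, Shahidi's formula for the $\mu$-function, and the formal degrees computed in \cite{HII,ILM}.

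Apply the inversion formula to $\cA(MW_s)$, for $0<\re s<\epsilon_0$, and use \eqref{fe}:
\begin{equation}\label{spec}
\cA(MW_s)(1)=\int\Gamma(s,\tau')\,J_{\tau'}(\cA(W_s))\,d\mu(\tau').
\end{equation}
Both sides are holomorphic for $0<\re s<\frac12$, so \eqref{spec} holds in that strip.

\subsubsection{The limit}
Put $s=\frac12-\epsilon$ and let $\epsilon\to0^+$. Our parameters are self-dual with trivial determinant, so
\[
\Gamma(s,\tau')=c_v(s)\,\gamma(2\epsilon,\wedge^2\tau,\psi)\big/\gamma(\epsilon,\tau'\otimes\tau,\psi).
\]
Near $s=0$, the gamma factor of a tempered parameter has no poles. Its zeros come from the constituents $|\cdot|^{\sqrt{-1}\,t}$ with $t$ small, each contributing a factor $s+\sqrt{-1}\,t$. The constituents of $\tau$ fall into $d+l_0$ classes $\{\varsigma,\varsigma^\vee\}$, and the numerator vanishes to order $d+l_0$.

Fix a tempered $\tau_1$, and write the nearby members of a family through it as
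\[
\tau'=\bigoplus_a\big(\delta'_a|\cdot|^{\sqrt{-1}\,t_a}\oplus\delta_a'^\vee|\cdot|^{-\sqrt{-1}\,t_a}\big)\oplus\tau_0' .
\]
For each class, let $I$ be the set of $a$ with $\delta_a'\simeq\varsigma$, after replacing some $\delta'_a$ by their duals. By \eqref{planch}, the density of $|\Gamma|\,d\mu$ is at most a constant times the product, over the classes, of
\[
\frac{\epsilon\prod_{a<b\in I}(t_a-t_b)^2}{\prod_{a\in I}(\epsilon^2+t_a^2)}\quad\text{if }\varsigma\not\subset\tau_0',
\qquad
\prod_{a\in I}\frac{t_a^2}{\epsilon^2+t_a^2}\quad\text{if }\varsigma\subset\tau_0' .
\]
The second expression is bounded. If $I\ne\emptyset$, the first is $O(\epsilon/(\epsilon^2+\min_It_a^2))$, so its integral is bounded. If $\varsigma$ does not occur in $\tau_1$, it equals $\epsilon$.

When $\tau_1\neq\tau$, some class does not occur in $\tau_1$, because $\tau$ is multiplicity free of the same dimension. So the mass near $\tau_1$ is $O(\epsilon)$. At archimedean places the implied constants grow polynomially, by Stirling's formula, and the decay of $J_{\tau'}$ absorbs them. Hence only an arbitrarily small neighbourhood of $\tau$ contributes to the limit of \eqref{spec}.

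Let $\gamma^*$ denote the leading coefficient of a gamma factor at $0$. As $(\epsilon,t)\to0$, we have near $\tau$
\[
\Gamma\,d\mu\sim c_v(\tfrac12)\,\frac{\gamma^*(\wedge^2\tau)\,|\gamma^*(\Sym^2\tau)|}{\gamma^*(\tau\otimes\tau)}\cdot\frac{(2\epsilon)^{d+l_0}}{\epsilon^{l_0}\prod_i(\epsilon^2+t_i^2)}\cdot\frac{2^{-l_0}\,dt}{(2\pi)^d}.
\]
The last two factors combine to the Poisson kernel $\prod_i\frac{\epsilon\,dt_i}{\pi(\epsilon^2+t_i^2)}$, which tends to the Dirac measure at $\tau$. The quotient of gamma factors is the sign of the real number $\gamma^*(\Sym^2\tau)$. This sign is $\epsilon(\frac12,\Sym^2\tau,\psi)$, since the local factor $L(s,\Sym^2\tau)$ is positive for $s>0$. The proposition follows. \qed

\section{Proof of Corollary \ref{cor}}\label{s4}

If $B\not\equiv0$, the local models exist, and when $\mathcal X=\{\mu\}$ the central value is non-zero by \eqref{f1}. For the converse, Theorem \ref{main} reduces us to showing that $\cI_S\not\equiv0$. As in \S\ref{proofmain}, we may assume that $\pi$ is the lift of a representation $\sigma$ of $\Mp_{2n-2}$. By \eqref{pl} it suffices to show that $\cI_N\not\equiv0$ on $\sigma$.

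By Gomez and Zhu \cite{GZ}, the $(S,\psi_S)$-equivariant forms on the full theta lift of $\sigma_v$ correspond to the $\psi_N^{-1}$-Whittaker functionals on $\sigma_v^\vee=\overline\sigma_v$. As $\pi_v$ is a quotient of that lift, $\sigma_v$ is $\psi_N$-generic.

We conclude as in \cite[\S2]{LM1}. Write $\sigma_v=I_2/I_1$, with $I_1\subset I_2$ submodules of a principal series $I$. The regularized Whittaker integral of matrix coefficients is non-zero on $I\times I^\vee$, as one sees on vectors compactly supported in the open Bruhat cell. It is therefore the product of the two Whittaker functionals, each unique up to a scalar. By exactness of the Whittaker functor, these do not vanish on $I_2$ and on $I_1^\perp$ respectively. The matrix coefficients on $I_2\times I_1^\perp$ are those of $\sigma_v$. So the local integral does not vanish on $\sigma_v$. \qed

\begin{thebibliography}{GGKPS}
\bibitem[AB]{AB} J. Adams and D. Barbasch, \emph{Genuine representations of the metaplectic group}, Compos. Math. 113 (1998).
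\bibitem[Ar]{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[BP1]{BP1} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem[BP2]{BP2} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in Relative trace formulas, Springer, 2021.
\bibitem[CKPSS]{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).
\bibitem[CST]{CST} J. Cogdell, F. Shahidi and T.-L. Tsai, \emph{Local Langlands correspondence for $\GL_n$ and the exterior and symmetric square $\varepsilon$-factors}, Duke Math. J. 166 (2017).
\bibitem[Fu]{Fu} M. Furusawa, \emph{On the theta lift from $\SO_{2n+1}$ to $\widetilde{\mathrm{Sp}}_n$}, J. Reine Angew. Math. 466 (1995).
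\bibitem[FM1]{FM1} M. Furusawa and K. Morimoto, \emph{Refined global Gross--Prasad conjecture on special Bessel periods and B\"ocherer's conjecture}, J. Eur. Math. Soc. 23 (2021).
\bibitem[FM2]{FM2} M. Furusawa and K. Morimoto, \emph{On the Gross--Prasad conjecture with its refinement for $(\SO(5),\SO(2))$ and the generalized B\"ocherer conjecture}, Compos. Math. 160 (2024).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\Mp_{2n}$}, Ann. of Math. 188 (2018).
\bibitem[GQT]{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).
\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I}, Compos. Math. 148 (2012).
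\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GZ]{GZ} R. Gomez and C.-B. Zhu, \emph{Local theta lifting of generalized Whittaker models associated to nilpotent orbits}, Geom. Funct. Anal. 24 (2014).
\bibitem[GGKPS]{GGKPS} D. Gourevitch, H. Gustafsson, A. Kleinschmidt, D. Persson and S. Sahi, \emph{A reduction principle for Fourier coefficients of automorphic forms}, Math. Z. 300 (2022).
\bibitem[GP]{GP} B. Gross and D. Prasad, \emph{On irreducible representations of $\SO_{2n+1}\times\SO_{2m}$}, Canad. J. Math. 46 (1994).
\bibitem[HK]{HK} J. Haan and S. Kwon, \emph{Bessel periods and theta correspondence for orthogonal groups}, arXiv:2612.11392.
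\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), with correction.
\bibitem[II]{II} A. Ichino and T. Ikeda, \emph{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010).
\bibitem[ILM]{ILM} A. Ichino, E. Lapid and Z. Mao, \emph{On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups}, Duke Math. J. 166 (2017).
\bibitem[Is]{Is} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups}, arXiv:2301.12143.
\bibitem[JS1]{JS1} D. Jiang and D. Soudry, \emph{The local converse theorem for $\SO(2n+1)$ and applications}, Ann. of Math. 157 (2003); \emph{Generic representations and local Langlands reciprocity law for $p$-adic $\SO_{2n+1}$}, in Contributions to automorphic forms, geometry, and number theory, 2004.
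\bibitem[JS2]{JS2} D. Jiang and D. Soudry, \emph{On the genericity of cuspidal automorphic forms of $\SO(2n+1)$}, I, J. Reine Angew. Math. 604 (2007); II, Compos. Math. 143 (2007).
\bibitem[Ka]{Ka} E. Kaplan, \emph{Complementary results on the Rankin--Selberg gamma factors of classical groups}, J. Number Theory 146 (2015).
\bibitem[La]{La} E. Lapid, \emph{On the root number of representations of orthogonal type}, Compos. Math. 140 (2004).
\bibitem[LM1]{LM1} E. Lapid and Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory 146 (2015).
\bibitem[LM2]{LM2} E. Lapid and Z. Mao, \emph{Whittaker--Fourier coefficients of cusp forms on $\widetilde{\mathrm{Sp}}_n$: reduction to a local statement}, Amer. J. Math. 139 (2017).
\bibitem[LM3]{LM3} E. Lapid and Z. Mao, \emph{On an analogue of the Ichino--Ikeda conjecture for Whittaker coefficients on the metaplectic group}, Algebra Number Theory 11 (2017).
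\bibitem[LMM]{LMM} E. Lapid, Z. Mao and K. Morimoto, \emph{Whittaker coefficients of cuspidal representations of symplectic and even orthogonal groups}, arXiv:2612.17567.
\bibitem[LR]{LR} E. Lapid and S. Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $\SO_{2n+1}$}, Ann. of Math. 157 (2003).
\bibitem[Liu]{Liu} Y. Liu, \emph{Refined global Gan--Gross--Prasad conjecture for Bessel periods}, J. Reine Angew. Math. 717 (2016).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem[Qi]{Qi} Y. Qiu, \emph{The Bessel period functional on $\SO(5)$: the nontempered case}, arXiv:1312.5793.
\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Sk]{Sk} S. Skryabin, appendix to A. Premet, \emph{Special transverse slices and their enveloping algebras}, Adv. Math. 170 (2002).
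\bibitem[So]{So} D. Soudry, \emph{Rankin--Selberg convolutions for $\SO_{2l+1}\times\GL_n$: local theory}, Mem. Amer. Math. Soc. 105 (1993); \emph{Rankin--Selberg convolutions: archimedean theory for $\SO_{2n+1}\times\GL_n$}, Ann. Sci. \'Ec. Norm. Sup. 28 (1995).
\bibitem[Wa]{Wa} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
\end{thebibliography}
\end{document}
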